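\documentclass[11pt]{amsart}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage[matrix,arrow]{xy}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\As}{\mathfrak{A}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\omax}{\otimes_{\max}}
\newcommand{\bH}{\overline{H}}
\newcommand{\tL}{\widetilde{\Lambda}}

\begin{document}
\title{The failure of excision in $K$-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Kasparov's $K$-homology does not satisfy excision, and construct a separable $C^*$-algebra that is $E$-equivalent to the complex numbers but has no $K$-homology at all. More generally, for separable $B$ the functor $KK(-,B)$ is half-exact only if it is zero, and the $E$-equivalence class of $A$ puts no constraint on the groups $KK_*(A,B)$.
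\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a projection in a separable $C^*$-algebra $A$. One way to attach an integer to $p$ is to find a continuous family of maps $\varphi_t\colon A\to K(H)$ that is asymptotically a $*$-homomorphism. For large $t$ the operator $\varphi_t(p)$ is near a finite rank projection, and the rank does not depend on $t$. The basic examples are compressions $\varphi_t(a)=q_taq_t$, where $A$ acts on $H$ and the $q_t$ are compact projections that asymptotically commute with $A$.

Once suspensions or formal differences are allowed, arbitrary families $(\varphi_t)$ give the $E$-theory groups $E_i(A,\C)$ of Connes and Higson \cite{CH}, and compressions give Kasparov's $K$-homology groups $K^i(A)=KK_i(A,\C)$. The second statement is made precise by the theorem of Dadarlat, Willett and Wu \cite{DWW} identifying $K^i(A)$ with the $K$-theory of the localization algebra $\mathcal{C}_L(A)$, which extends work of Yu \cite{Yu} and of Qiao and Roe \cite{QR}. By \cite[Section 5]{DWW}, passing from compressions to arbitrary families gives the canonical comparison map
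\begin{equation}\label{eq:comp}
K^i(A)\cong K_i(\mathcal{C}_L(A))\longrightarrow E_i(A,\C).
\end{equation}
Is this map always an isomorphism? By the universal property of $E$-theory \cite{Hig90,CH}, it is equivalent to ask whether $K$-homology satisfies excision, so that every extension of separable $C^*$-algebras has a six-term exact sequence.

Excision for commutative $C^*$-algebras goes back to Brown, Douglas and Fillmore \cite{BDF}. It holds in both variables of $KK$-theory for nuclear $C^*$-algebras \cite{Kas}, and more generally for semisplit extensions \cite{CS}. Skandalis \cite{Sk91} proved that the bifunctor $KK$ is not half-exact in general, and so differs from $E$-theory. Thus there is a $C^*$-algebra $N$ with $E(N,N)=0$ and $KK(N,N)\neq0$. This does not decide the question for a coefficient algebra fixed in advance. Indeed, Manuilov and Thomsen \cite{MT} showed that $KK$-theory with coefficients in a stable corona algebra is $E$-theory, and is therefore half-exact. To our knowledge the case of $K$-homology has remained open, as has that of any nuclear coefficient algebra which is not $KK$-contractible.

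In this paper we answer the question for every separable coefficient algebra. Our main result (Theorem~\ref{thm:main}) says that for all separable $C^*$-algebras $A$ and $B$ there are a separable $C^*$-algebra $Y$ and a projection $e\in Y$ such that
\begin{equation}\label{eq:main}
\begin{gathered}
A\to A\omax Y,\quad a\mapsto a\otimes e,\quad\text{is an $E$-equivalence,}\\
\text{and}\quad KK_*(A\omax Y,B)=0.
\end{gathered}
\end{equation}
For $A=B=\C$ we obtain a separable $C^*$-algebra with
\[
K_0(Y)\cong E_0(Y,\C)\cong\Z,\qquad K_1(Y)=0,\qquad K^*(Y)\cong K_*(\mathcal{C}_L(Y))=0.
\]
In particular, the universal coefficient theorem fails for $K$-homology. It also follows from \eqref{eq:main} that for separable $B$,
\[
KK(-,B)\text{ is half-exact}\iff KK(B,B)=0,
\]
and that the Milnor sequence for inductive limits fails for $KK(-,B)$ unless this functor is zero (Corollary~\ref{cor:half}). Moreover, given any separable $A_0$ and $A_1$, there is a separable $A$ which is $E$-equivalent to $A_0$ and has the $K$-homology of $A_1$ (Corollary~\ref{cor:factor}). So the map \eqref{eq:comp} is in general neither injective nor surjective.

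The algebra $Y$ is not exact, and our results do not bear on the universal coefficient problem for nuclear $C^*$-algebras. We do determine what happens to excision for exact $C^*$-algebras. If $B$ is nuclear, then $KK(-,B)$ satisfies excision for all locally split extensions, and hence for all extensions with exact middle term (Theorem~\ref{thm:local}). On the other hand, there is an exact $C^*$-algebra $N$ with $E(N,N)=0$ and $KK(N,N)\ne0$, for which $KK(-,N)$ is not half-exact on exact $C^*$-algebras (Theorem~\ref{thm:exact}). Finally, the two sides of \eqref{eq:comp} differ for a naturally occurring algebra: when $i=1$ and $A$ is the full $C^*$-algebra of an arithmetic group $\Z^6\rtimes SL_3(\Z)$, the cokernel is uncountable (Theorem~\ref{thm:group}).

The proof of \eqref{eq:main} uses Kazhdan projections in minimal tensor products, a tool that goes back to Wassermann \cite{Was} and Skandalis \cite{Sk91}; see also \cite{HLS,Oz03}. We link the summands of such a projection by a shift, using representations whose dimensions have bounded ratios. Ozawa \cite{Oz26} recently used such representations to produce a proper isometry in a tensor product of stably finite $C^*$-algebras, and we claim no originality for that device. We also work at a fixed finite set and tolerance, in the spirit of the controlled $KK$-theory of Willett and Yu \cite{WY}. The new step is a counting argument. At a fixed scale there are only countably many homotopy classes of completely positive maps, while our construction has uncountably many versions, and a nontrivial class would remember which version it came from.

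Section~\ref{sec:almost} gives a criterion for the vanishing of $KK$-groups in terms of almost multiplicative maps. Section~\ref{sec:kazhdan} constructs the building blocks of $Y$, and already contains a short explicit counterexample to excision. The statement \eqref{eq:main} and its consequences are proved in Section~\ref{sec:vanish}. Section~\ref{sec:local} treats locally split extensions, and Section~\ref{sec:group} treats the group $C^*$-algebra.

\section{Almost multiplicative maps}\label{sec:almost}

We write $\otimes$ for the minimal tensor product, $\odot$ for the algebraic one, $\K$ for the compact operators, and `c.p.c.'\ for completely positive and contractive. Put $\N=\{1,2,\dots\}$, $T=[0,\infty)$, $CA=C_0((0,1],A)$ and $SA=C_0((0,1),A)$. An asymptotic morphism from $A$ to $B$ is a $*$-homomorphism from $A$ to $\As B=C_b(T,B)/C_0(T,B)$, or a family of maps $(\varphi_t)$ representing it.

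For standard facts on $KK$-theory and $E$-theory we refer to \cite{Bla}. We shall use that a homotopy invariant, stable functor from separable $C^*$-algebras to abelian groups factors through $KK$ if it is split exact \cite{Hig87}, and through $E$ if it is half-exact \cite{Hig90,CH}. We shall also use that $E$-theory has six-term exact sequences for all extensions, and a Milnor $\varprojlim^1$ sequence for all sequential inductive limits in the first variable \cite[Chapters 6 and 7]{GHT}.

The mapping cone of $q\colon A\to Q$ is $C_q=\{(a,g)\in A\oplus CQ: g(1)=q(a)\}$. Suppose that $q$ is surjective with kernel $J$. Then $J$ is an ideal of $C_q$ with contractible quotient $CQ$. The inclusion $J\to C_q$ extends to the c.p.c.\ map
\begin{equation}\label{eq:sigma}
\sigma\colon A\to C_q,\qquad \sigma(a)=(a,\ s\mapsto s\,q(a)).
\end{equation}
The mapping cone of this inclusion is $N_q=\{g\in C_0((0,1],C_q): g(1)\in J\}$, and there is an extension with contractible ends
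\begin{equation}\label{eq:N}
0\to CJ\to N_q\to SCQ\to0.
\end{equation}
We say that $KK(-,B)$ \emph{satisfies excision} for $q$ if $KK_*(C_q,B)\to KK_*(J,B)$ is an isomorphism, or equivalently if $KK_*(N_q,B)=0$. In that case the Puppe sequence of $q$ becomes the six-term exact sequence of the extension \cite{CS}.

By a \emph{c.p.c.\ asymptotic morphism} we mean a point-norm continuous, asymptotically multiplicative family $(\varphi_t)_{t\in T}$ of c.p.c.\ maps. Homotopies between these are required to be c.p.c.\ as well.

\begin{theorem}[Houghton-Larsen and Thomsen, \cite{HLT}; see also {\cite[Section 5]{DM}}]\label{thm:HLT}
For separable $A$ and $B$, the group $KK(A,B)$ is naturally isomorphic to the group of homotopy classes of c.p.c.\ asymptotic morphisms from $SA\otimes\K$ to $SB\otimes\K$. The comparison map to $E(A,B)$ is given by forgetting complete positivity.
\end{theorem}

For a finite set $F\subset A$ and $\varepsilon>0$, let $\M_{F,\varepsilon}(A,B)$ be the space of c.p.c.\ maps $\varphi\colon A\to B$ such that
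\[
\|\varphi(ab)-\varphi(a)\varphi(b)\|<\varepsilon\qquad\text{for all }a,b\in F,
\]
with the point-norm topology. We call a map \emph{$(F,\varepsilon)$-null} if it belongs to the path component of $0$ in this space.

\begin{lemma}\label{lem:count}
If $A$ and $B$ are separable, then $\M_{F,\varepsilon}(A,B)$ has at most countably many path components.
\end{lemma}

\begin{proof}
Evaluation on a dense sequence embeds the convex set of all c.p.c.\ maps in $B^{\N}$. This set is therefore second countable, and has a basis of convex open subsets. Since $\M_{F,\varepsilon}(A,B)$ is open in it, the path components are disjoint open sets.
\end{proof}

\begin{definition}\label{def:null}
A $*$-homomorphism $f\colon A\to A'$ is \emph{$B$-null} if for every finite $F\subset A$ and $\varepsilon>0$ there are a finite $G\subset A'$ and $\delta>0$ such that $\varphi\circ f$ is $(F,\varepsilon)$-null for all $\varphi\in\M_{G,\delta}(A',B)$. A $C^*$-algebra is \emph{$B$-null} if its identity map is.
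\end{definition}

As all the maps involved are linear and contractive, it is enough to test this condition for $\varepsilon=1/k$ and for $F$ contained in a given dense subset of the unit ball of $A$. Note also that a $B$-null map is $B_0$-null for each direct summand $B_0$ of $B$.

\begin{lemma}\label{lem:vanish}
Let $A$ and $B$ be separable, and put $B'=\bigoplus_{j=1}^3S^jB\otimes\K$. If $SA\otimes\K$ is $B'$-null, then $KK_*(A,B)=0$.
\end{lemma}

\begin{proof}
Put $A_0=SA\otimes\K$, and let $B_0$ be $SB\otimes\K$ or $S^2B\otimes\K$. Then $A_0$ is both $B_0$-null and $SB_0$-null. By Theorem~\ref{thm:HLT} it suffices to show that every c.p.c.\ asymptotic morphism $(\varphi_t)$ from $A_0$ to $B_0$ is homotopic to zero.

Choose increasing finite sets $F_k\subset A_0$ with dense union and $\varepsilon_k\searrow0$, and write $\M_k(X)=\M_{F_k,\varepsilon_k}(A_0,X)$. We make these choices inductively, so that every element of $\M_{k+1}(X)$ is connected to $0$ in $\M_k(X)$, for $X=B_0$ and for $X=SB_0$. Choose $t_k\nearrow\infty$ such that $\varphi_t\in\M_{k+2}(B_0)$ for $t\geq t_k$, and a path $h_k$ from $\varphi_{t_k}$ to $0$ in $\M_{k+1}(B_0)$.

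Define a map on the boundary of the rectangle $[t_k,t_{k+1}]\times[0,1]$ by using $\varphi_t$ on the bottom, $h_k$ and $h_{k+1}$ on the sides, and $0$ on the top. This is a loop in $\M_{k+1}(B_0)$ based at $0$, that is, an element of $\M_{k+1}(SB_0)$. It is connected to $0$ in $\M_k(SB_0)$, so it extends to a map from the whole rectangle to $\M_k(B_0)$. These extensions fit together on $[t_1,\infty)\times[0,1]$. We extend over $[0,t_1]\times[0,1]$ by retracting this rectangle onto its bottom, right and top sides. The result is a c.p.c.\ asymptotic morphism from $A_0$ to $C([0,1],B_0)$ joining $(\varphi_t)$ to zero.
\end{proof}

\section{Kazhdan projections}\label{sec:kazhdan}

Let $\Gamma$ be the group of $5\times5$ integer matrices of the block form
\[
\begin{pmatrix}1&x&c\\0&g&y\\0&0&1\end{pmatrix},\qquad g\in SL_3(\Z).
\]
The subgroups $\{x=0,\ c=0\}$ and $\{y=0,\ c=0\}$ are isomorphic to $\Z^3\rtimes SL_3(\Z)$, which has property (T) \cite[Section 1.7]{BHV}. Every element of $\Gamma$ is a product of six elements of these subgroups, because the central elements are commutators. A vector that is sufficiently almost invariant for $\Gamma$ is therefore almost invariant uniformly over $\Gamma$, and so $\Gamma$ has property (T). Hence $C^*(\Gamma)$ contains the \emph{Kazhdan projection}, which acts in every unitary representation as the projection onto the invariant vectors.

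Let $p_n$ be the $n$th prime. Let $\pi_n$ be the representation of $\Gamma$, on a Hilbert space $H_n$, induced from the character $\exp(2\pi ic/p_n)$ of the subgroup $\{y\equiv0\bmod p_n\}$. On the Heisenberg subgroup $\{g=1\}$ this is the Schr\"odinger representation on $\ell^2((\Z/p_n)^3)$. So the $\pi_n$ are irreducible and pairwise inequivalent, and by Bertrand's postulate their dimensions $d_n=p_n^3$ satisfy
\[
d_n<d_{n+1}\leq 8d_n.
\]
Let $\bar\pi=\bigoplus_n\bar\pi_n$ be the sum of the conjugate representations, acting on $\bH=\bigoplus_n\bH_n$, and put
\[
D=C^*(\bar\pi(\Gamma))\subset\prod_nL(\bH_n).
\]
This $C^*$-algebra is separable. We write $\ev_n\colon D\to L(\bH_n)\subset K(\bH)$ for the coordinate maps.

Let $\Omega$ be the uncountable family of those subsets of $\N$ that contain all odd numbers. Fix $\omega\in\Omega$. For $n\in\omega$ let $n'$ be the next element of $\omega$, so that $d_{n'}\leq64d_n$. Let $\pi_\omega=\bigoplus_{n\in\omega}\pi_n$ act on $H_\omega=\bigoplus_{n\in\omega}H_n$, and choose an isometry $v$ of $H_\omega$ that maps each $H_n$ into $H_{n'}$. Define
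\[
W=C^*(\pi_\omega(\Gamma),v,K(H_\omega)),\qquad q\colon W\to Q=W/K(H_\omega),\qquad Z_\omega=C_q.
\]
Thus $Z_\omega$ is separable, and there is an extension
\begin{equation}\label{eq:Z}
0\to K(H_\omega)\to Z_\omega\to CQ\to0.
\end{equation}
We fix a rank one projection $e\in L(H_1)\subset Z_\omega$, and write $\bar e\in L(\bH_1)$ for its conjugate.

Let $P\in W\otimes D$ be the image of the Kazhdan projection under $\pi_\omega\otimes\bar\pi$. By Schur's lemma, $P$ is the strong sum $\sum_{n\in\omega}P_n$, where $P_n$ is the rank one projection onto the unit vector
\[
\xi_n=d_n^{-1/2}\sum_i\eta_i\otimes\bar\eta_i\in H_n\otimes\bH_n
\]
and $(\eta_i)$ is any orthonormal basis of $H_n$. Hence
\begin{equation}\label{eq:evP}
(\id\otimes\ev_n)(P)=\begin{cases}P_n&\text{if }n\in\omega,\\0&\text{if }n\notin\omega.\end{cases}
\end{equation}
These operators are compact, and the maps $\id\otimes\ev_n$ separate the points of the minimal tensor product $Q\otimes D$. It follows that $(q\otimes\id)(P)=0$.

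Extend $\bar v$ by zero to an operator on $\bH$, and put $X=P(v\otimes\bar v)P$. Since $\langle(v\otimes\bar v)\xi_n,\xi_{n'}\rangle=(d_n/d_{n'})^{1/2}$, we have
\begin{equation}\label{eq:X}
X\xi_n=(d_n/d_{n'})^{1/2}\,\xi_{n'}\qquad\text{for all }n\in\omega.
\end{equation}
Both $P$ and $X$ lie in the kernel of $q\otimes\id\colon W\otimes L(\bH)\to Q\otimes L(\bH)$. On this kernel the map $\sigma\otimes\id$ obtained from \eqref{eq:sigma} is the $*$-homomorphism $x\mapsto(x,0)$. We use it to regard $P$ as a projection in $Z_\omega\otimes D$, and $X$ as an element of $Z_\omega\otimes L(\bH)$. Formula \eqref{eq:evP} remains valid.

These elements already give a counterexample to excision.

\begin{proposition}\label{prop:first}
Let $\omega=\N$. Then the restriction map $K^0(Z_\omega)\to K^0(K(H_\omega))=\Z$ is zero. Consequently $K^0(N_q)$ contains a copy of $\Z$, and $K^0$ is not half-exact on the extension \eqref{eq:N}.
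\end{proposition}

\begin{proof}
Write $Z=Z_\omega$, and use bars for the objects constructed in the same way from $\bar\pi$ and $\bar v$. By symmetry, the elements $P$ and $X$ of $W\otimes\overline W$ are annihilated by both $q\otimes\id$ and $\id\otimes\bar q$. On the intersection of these two kernels, $\sigma\otimes\bar\sigma$ is the $*$-homomorphism $x\mapsto(x,0,0,0)$, with values in $Z\otimes\overline Z$. By \eqref{eq:X} we have $X^*X\geq P/8$. So the partial isometry $V$ in the polar decomposition of $X$ lies in the same intersection, and it satisfies $V^*V=P$ and $VV^*=P-P_1$. Therefore
\[
[e\otimes\bar e]=[P_1]=0\quad\text{in }K_0(Z\otimes\overline Z).
\]
If $x\in K^0(Z)$ restricts to the integer $k$, then $x\otimes1\in KK(Z\otimes\overline Z,\overline Z)$ maps $[e\otimes\bar e]$ to $k[\bar e]$. By \eqref{eq:Z}, the class $[\bar e]$ generates $K_0(\overline Z)\cong\Z$, and so $k=0$. The last assertion follows from the Puppe sequence $K^0(Z)\to K^0(K(H_\omega))\to K^0(N_q)$.
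\end{proof}

For the main theorem we need to know that all the $P_n$ are homotopic to one another at a single scale. Call a set $\PP\subset Z_\omega\otimes L(\bH)$ \emph{uniform} if for every $\eta>0$ there are $z_1,\dots,z_r\in Z_\omega$ such that every element of $\PP$ is within $\eta$ of a sum $\sum_iz_i\otimes b_i$ with $\|b_i\|\leq1$. A finite union of uniform sets is uniform.

\begin{lemma}\label{lem:uniform}
For each $\omega\in\Omega$ there is a uniform set $\PP$ of projections in $Z_\omega\otimes L(\bH)$ which contains $P$, and such that every $P_n$ with $n\in\omega$ is connected to $e\otimes\bar e$ by a norm continuous path in $\PP\cap(Z_\omega\otimes K(\bH))$.
\end{lemma}

\begin{proof}
For $n\in\omega$ and $\theta\in[0,\pi/2]$, let $p_{n,\theta}$ be the projection onto $\cos\theta\,\xi_n+\sin\theta\,\xi_{n'}$. This is a path from $P_n$ to $P_{n'}$. Let $E_n$ be the projection of $\bH$ onto $\bH_n$. By \eqref{eq:X},
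\[
p_{n,\theta}=P(1\otimes b)+X(1\otimes b')+(1\otimes b')X^*,
\]
where $b=\cos^2\theta\,E_n+\sin^2\theta\,E_{n'}$ and $b'=\cos\theta\sin\theta\,(d_{n'}/d_n)^{1/2}E_n$. We have $\|b\|\leq1$ and $\|b'\|\leq4$. Approximating the two fixed elements $P$ and $X$ by sums of elementary tensors, we see that $P$ and the $p_{n,\theta}$ form a uniform set. It remains to add the rank one projections of the finite-dimensional algebra $L(H_1)\otimes L(\bH_1)$. These form a path connected uniform set containing $P_1$ and $e\otimes\bar e$.
\end{proof}

\section{A vanishing theorem}\label{sec:vanish}

We begin with the counting argument. It is essential here that the algebra $D$ does not depend on $\omega$.

\begin{proposition}\label{prop:key}
Let $A$ and $B$ be separable $C^*$-algebras, with $B$ stable. For all but countably many $\omega\in\Omega$, the $*$-homomorphism
\[
\iota\colon A\to A\omax Z_\omega,\qquad \iota(a)=a\otimes e,
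\]
is $B$-null.
\end{proposition}

\begin{proof}
Only countably many pairs $(F,\varepsilon)$ need to be tested, so we may fix one, with $F$ in the unit ball of $A$ and $\varepsilon\leq1$. For $\psi\in\M_{F,\varepsilon}(A,B\otimes D)$, let $\operatorname{supp}\psi$ be the set of $n\in\N$ for which
\[
(\id\otimes\ev_n)\circ\psi\colon A\to B\otimes K(\bH)
\]
is not $(F,\varepsilon)$-null. This set depends only on the path component of $\psi$. By Lemma~\ref{lem:count}, only countably many subsets of $\N$ arise in this way. Let $\omega\in\Omega$ be a set that does not arise, and write $Z=Z_\omega$. We shall find $G$ and $\delta$ as in Definition~\ref{def:null}.

For $a\in A$, the map $z\mapsto a\otimes z$ from $Z$ to $A\omax Z$ has completely bounded norm at most $\|a\|$, since it is a $*$-homomorphism into the multiplier algebra followed by multiplication by $a\otimes1$. It therefore induces a map
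\[
Z\otimes L(\bH)\to(A\omax Z)\otimes L(\bH),\qquad x\mapsto a\otimes x,
\]
of norm at most $\|a\|$. We have $(a\otimes x)(b\otimes y)=ab\otimes xy$ and $(a\otimes x)^*=a^*\otimes x^*$. Given a c.p.c.\ map $\varphi\colon A\omax Z\to B$, write $\Phi=\varphi\otimes\id_{L(\bH)}$. For each projection $p\in Z\otimes L(\bH)$ we obtain a c.p.c.\ map
\[
\varphi_p\colon A\to B\otimes L(\bH),\qquad\varphi_p(a)=\Phi(a\otimes p),
\]
which depends continuously on $p$.

Let $\PP$ be as in Lemma~\ref{lem:uniform}, and let $z_1,\dots,z_r$ witness its uniformity for $\eta=\varepsilon/8$. Put
\[
G=\{a\otimes z_i: a\in F,\ 1\leq i\leq r\},\qquad\delta=\eta/r^2,
\]
and let $\varphi\in\M_{G,\delta}(A\omax Z,B)$. Given $p\in\PP$, choose $y=\sum_iz_i\otimes b_i$ with $\|b_i\|\leq1$ and $\|p-y\|\leq\eta$. For $a,b\in F$, expanding the sums gives
\[
\|\Phi(ab\otimes y^2)-\Phi(a\otimes y)\Phi(b\otimes y)\|\leq r^2\delta=\eta.
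\]
Replacing $y$ by $p$ changes each of the two terms by at most $3\eta$. Hence
\begin{equation}\label{eq:unif}
\|\varphi_p(ab)-\varphi_p(a)\varphi_p(b)\|\leq7\eta<\varepsilon\qquad\text{for all }p\in\PP,\ a,b\in F.
\end{equation}

In particular $\varphi_P\in\M_{F,\varepsilon}(A,B\otimes D)$. By \eqref{eq:evP}, the map $(\id\otimes\ev_n)\circ\varphi_P$ is zero for $n\notin\omega$, and equals $\varphi_{P_n}$ for $n\in\omega$. By Lemma~\ref{lem:uniform} and \eqref{eq:unif}, each of these maps $\varphi_{P_n}$ is connected in $\M_{F,\varepsilon}(A,B\otimes K(\bH))$ to
\[
\varphi_{e\otimes\bar e}\colon a\mapsto\varphi(\iota(a))\otimes\bar e.
\]
If the last map were not $(F,\varepsilon)$-null, we would have $\operatorname{supp}\varphi_P=\omega$, contrary to the choice of $\omega$. So it is $(F,\varepsilon)$-null.

Since $B$ is stable, there is an isomorphism $\kappa\colon B\otimes K(\bH)\to B$ such that $b\mapsto\kappa(b\otimes\bar e)$ is homotopic to $\id_B$ through $*$-homomorphisms. Composing with $\kappa$ and using this homotopy, we conclude that $\varphi\circ\iota$ is $(F,\varepsilon)$-null.
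\end{proof}

\begin{theorem}\label{thm:main}
Let $A$ and $B$ be separable $C^*$-algebras. There are a separable $C^*$-algebra $Y$ and a projection $e\in Y$ with the following properties.
\begin{enumerate}[(a)]
\item For every separable $C^*$-algebra $R$, the map $R\to R\omax Y$ given by $x\mapsto x\otimes e$ is an $E$-equivalence.
\item $KK_i(A\omax Y,B)=0$ for $i=0,1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $A_0=SA\otimes\K$, and let $B'$ be as in Lemma~\ref{lem:vanish}. Using Proposition~\ref{prop:key}, choose $\omega_1,\omega_2,\ldots\in\Omega$ inductively so that each of the maps
\[
A_k\to A_{k+1}:=A_k\omax Z_{\omega_{k+1}},\qquad x\mapsto x\otimes e,
\]
is $B'$-null. Put $Y_0=\C$ and $Y_{k+1}=Y_k\omax Z_{\omega_{k+1}}$. Let $Y$ be the inductive limit along the maps $x\mapsto x\otimes e$, and denote the image of $1\in Y_0$ again by $e$. Maximal tensor products commute with inductive limits, so $R\omax Y=\varinjlim R\omax Y_k$.

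(a) The extension \eqref{eq:Z} remains exact after taking the maximal tensor product with $R\omax Y_k$, and its quotient remains contractible. By the six-term sequence and stability, each map $R\omax Y_k\to R\omax Y_{k+1}$ is an $E$-equivalence. The Milnor sequence now shows that $E(R\omax Y,-)\to E(R,-)$ is an isomorphism of functors, which proves (a).

(b) Put $\widehat A=\varinjlim A_k=S(A\omax Y)\otimes\K$. By Lemma~\ref{lem:vanish} it suffices to show that $\widehat A$ is $B'$-null. Slicing by a state of $Z_{\omega_{k+1}}$ that takes the value $1$ on $e$ gives a c.p.c.\ left inverse of $A_k\to A_{k+1}$. So we may regard the $A_k$ as subalgebras of $\widehat A$, and there are c.p.c.\ maps $\rho_k\colon\widehat A\to A_k$ that restrict to the identity on $A_k$.

It is enough to test pairs $(F,\varepsilon)$ with $F$ contained in some $A_k$. Choose $G\subset A_{k+1}$ and $\delta$ using the fact that $A_k\to A_{k+1}$ is $B'$-null, and let $\varphi\in\M_{G,\delta}(\widehat A,B')$. Then $\varphi|_{A_k}$ is $(F,\varepsilon)$-null, and hence so is $\varphi\circ\rho_k$. All maps on the line segment from $\varphi$ to $\varphi\circ\rho_k$ agree on $A_k$, so this segment lies in $\M_{F,\varepsilon}(\widehat A,B')$. Thus $\varphi$ is $(F,\varepsilon)$-null.
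\end{proof}

\begin{corollary}\label{cor:Y}
There is a separable $C^*$-algebra $Y$ which is $E$-equivalent to $\C$, and which satisfies $KK_*(Y,B)=0$ for every separable $B$ satisfying the universal coefficient theorem. In particular $K_0(Y)\cong\Z$ and $K^*(Y)=0$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to the pair $(\C,c_0(\N))$. If $B$ satisfies the universal coefficient theorem, a free resolution of $K_*(B)$ places $B$ in an exact triangle of the triangulated category $KK$ \cite{MN} whose other two terms are direct summands of $c_0(\N)\oplus Sc_0(\N)$. The functor $KK_*(Y,-)$ vanishes on these two terms, and hence on $B$.
\end{proof}

\begin{corollary}\label{cor:half}
For a separable $C^*$-algebra $B$, the following are equivalent.
\begin{enumerate}[(a)]
\item The functor $KK(-,B)$ is half-exact on separable $C^*$-algebras.
\item The map $KK(A,B)\to E(A,B)$ is injective for all separable $A$.
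\item $KK(A,B)=0$ whenever $A$ is the inductive limit of a sequence of contractible separable $C^*$-algebras.
\item $KK(B,B)=0$.
\end{enumerate}
Moreover, $KK(A,B)\to E(A,B)$ is surjective for all separable $A$ if and only if $E(B,B)=0$.
\end{corollary}

\begin{proof}
If (d) holds then $KK(-,B)=0$, and the other conditions follow. For the converses, apply Theorem~\ref{thm:main} with $A=B$, and let $N$ be the mapping cone of $B\to B\omax Y$. The Puppe sequences show that $N$ is $E$-equivalent to $0$ and that $KK(N,B)\cong KK(B,B)$. It is therefore enough to show that each of (a), (b) and (c) implies $KK(N,B)=0$.

This is clear for (b). If (a) holds, then the covariant functor $\operatorname{Hom}(KK(-,B),\mathbb{Q}/\Z)$ is half-exact, stable and homotopy invariant. It factors through $E$-theory and so vanishes on $N$, which gives $KK(N,B)=0$.

For (c), note that the identity of $S^2N\otimes\K$ is null-homotopic as an asymptotic morphism. Separable $C^*$-algebras that are isomorphic in the asymptotic homotopy category are shape equivalent \cite{Dad}. A separable $C^*$-algebra that is shape equivalent to $0$ is the inductive limit of a sequence of separable projective $C^*$-algebras \cite{Thi}, and these are contractible. So (c) gives $KK(N,B)\cong KK(S^2N\otimes\K,B)=0$.

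Finally, $KK(B\omax Y,B)=0$ while $E(B\omax Y,B)\cong E(B,B)$. Hence surjectivity forces $E(B,B)=0$. Conversely, $E(B,B)=0$ implies $E(-,B)=0$.
\end{proof}

The next corollary shows that any map induced by a $KK$-class can be realized by changing a $C^*$-algebra within its $E$-equivalence class.

\begin{corollary}\label{cor:factor}
Let $A_0$, $A_1$ and $B$ be separable $C^*$-algebras and let $f\in KK(A_0,A_1)$. There are a separable $C^*$-algebra $A$ and a factorization $f=h\circ g$, such that $g\in KK(A_0,A)$ is an $E$-equivalence and $h\in KK(A,A_1)$ induces an isomorphism $KK_*(A_1,B)\cong KK_*(A,B)$.
\end{corollary}

\begin{proof}
Complete $f$ to an exact triangle, shown as the top row below. Let $\iota\colon R\to R\omax Y$ be given by Theorem~\ref{thm:main} for the pair $(R,B)$, and complete $\iota\circ\partial$ to an exact triangle, shown as the bottom row. The axioms of a triangulated category provide $g$ making the diagram commute:
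\[
\xymatrix{
SA_1\ar[r]^-{\partial}\ar@{=}[d]&R\ar[r]\ar[d]^{\iota}&A_0\ar[r]^{f}\ar[d]^{g}&A_1\ar@{=}[d]\\
SA_1\ar[r]&R\omax Y\ar[r]&A\ar[r]^{h}&A_1.}
\]
Both rows are isomorphic to mapping cone sequences, so they induce long exact sequences in $KK$-theory and in $E$-theory. As $\iota$ is an $E$-equivalence, so is $g$, by the five lemma. As $KK_*(R\omax Y,B)=0$, the class $h$ induces an isomorphism on $KK_*(-,B)$.
\end{proof}

\section{Locally split extensions}\label{sec:local}

Put $L=L(\ell^2)$. We call an extension \emph{locally split} if it remains exact after applying $-\otimes L$. By a theorem of Effros and Haagerup \cite{EH}, this is equivalent to the existence of completely positive lifts on finite-dimensional operator systems. Every extension with exact middle term is locally split, and its ideal and quotient are exact \cite[Chapter 9]{BO}. We also recall Kirchberg's theorem \cite{Kir} that $A$ has the local lifting property if and only if $A\omax L=A\otimes L$.

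Write $B_\infty=\ell^\infty(\N,B)/c_0(\N,B)$. We call a $*$-homomorphism $A\to B_\infty$ \emph{spatial} if the induced map $A\odot L\to(B\otimes L)_\infty$ is continuous for the minimal norm. The following lemma is a variant of the lifting arguments in \cite{EH,Kir}.

\begin{lemma}\label{lem:lift}
If $A$ is separable and $B$ is nuclear, then every spatial $*$-homomorphism $\Psi\colon A\to B_\infty$ is represented by a sequence of c.p.c.\ maps from $A$ to $B$.
\end{lemma}

\begin{proof}
The unitization of $\Psi$ is spatial, and a lift of it can be cut down by suitable elements of an approximate unit of $B$ to give a lift of $\Psi$. So we may assume that $A$, $B$ and $\Psi$ are unital. By a diagonal argument, it is enough to find c.p.c.\ maps $A\to B$ that represent $\Psi$ on a given finite-dimensional operator system $V\subset A$.

Choose unital self-adjoint linear maps $\psi_i\colon V\to B$ representing $\Psi|_V$. Choose $x_i\in V\otimes M_{k_i}$ of norm one with $\|(\psi_i\otimes\id)(x_i)\|\geq\|\psi_i\|_{cb}-1/i$. The sequence $(x_i)$ is an element of norm one in $V\otimes\prod_iM_{k_i}\subset A\odot L$, so spatiality gives $\|\psi_i\|_{cb}\to1$.

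As $B$ is nuclear, there are unital completely positive maps $\alpha_i\colon B\to M_{l_i}$ and $\beta_i\colon M_{l_i}\to B$ with $\|\beta_i\alpha_i\psi_i-\psi_i\|\to0$. A unital self-adjoint map $\theta\colon V\to M_l$ is within $2(\|\theta\|_{cb}-1)$ of a unital completely positive map \cite[Appendix B]{BO}, and the latter extends to $A$ by Arveson's theorem. Apply this to $\theta=\alpha_i\psi_i$, and compose with $\beta_i$.
\end{proof}

\begin{lemma}\label{lem:contr}
Let $0\to I\to N\xrightarrow{p}R\to0$ be a locally split extension of separable $C^*$-algebras, with $I$ and $R$ contractible. Then $N$ is $B$-null for every nuclear $B$.
\end{lemma}

\begin{proof}
We first construct a spatial $*$-homomorphism $\Theta\colon N\to(CN)_\infty$ whose evaluation at $1$ is the inclusion of $N$ in $N_\infty$. Let $(u_i)$ be an approximate unit of $I$ that is quasicentral in $N$, and put $u_i(r)=r+(1-r)u_i$ for $r\in[0,1]$. As in the Connes--Higson construction, the formula
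\[
f\otimes x\mapsto\big(r\mapsto f(u_i(r))\,x\big)_i
\]
defines a $*$-homomorphism $CN\to M_\infty$, where $M=\{g\in C([0,1],N): g(0)\in I\}$. For $x\in I$ we have $f(u_i(r))x\to f(1)x$ uniformly in $r$. So this $*$-homomorphism descends to $CN/SI\cong C_p$, and at $r=1$ it is the projection $C_p\to N$.

The same formula with $u_i\otimes1$ in place of $u_i$ defines a $*$-homomorphism on $C(N\otimes L)/S(I\otimes L)$. Since the extension is locally split, this quotient is the mapping cone of $p\otimes\id_L$, which contains $C_p\otimes L$. Hence our map $C_p\to M_\infty$ is spatial. A contraction of $R$ gives a $*$-homomorphism $N\to C_p$ that splits the projection. Concatenation with a contraction of $I$ gives a $*$-homomorphism $M\to CN$ that preserves the value at $1$. We let $\Theta$ be the composition $N\to C_p\to M_\infty\to(CN)_\infty$.

Suppose now that $N$ is not $B$-null. Then there are a pair $(F,\varepsilon)$ and an asymptotically multiplicative sequence of c.p.c.\ maps $\varphi_j\colon N\to B$, none of which is $(F,\varepsilon)$-null. The induced maps $C\varphi_j\colon CN\to CB$ are also asymptotically multiplicative. Let $(x_k)$ be dense in $N$, and let $(\theta_i(x_k))_i$ represent $\Theta(x_k)$. After passing to a subsequence, we may assume that $C\varphi_i$ is multiplicative up to $1/i$ on $\{\theta_i(x_1),\dots,\theta_i(x_i)\}$. Then
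\[
\Psi=(C\varphi_i)_i\circ\Theta\colon N\to(CB)_\infty
\]
is a $*$-homomorphism. It is spatial because $\Theta$ is spatial and the $C\varphi_i$ are completely contractive. By Lemma~\ref{lem:lift}, it is represented by c.p.c.\ maps $\Psi_i\colon N\to CB$.

For large $i$, the map $\Psi_i$ is a path in $\M_{F,\varepsilon}(N,B)$ from $0$ to its evaluation $\psi_i$ at $1$. Since $\psi_i-\varphi_i\to0$ pointwise, the segment from $\psi_i$ to $\varphi_i$ also lies in $\M_{F,\varepsilon}(N,B)$ for large $i$. So $\varphi_i$ is $(F,\varepsilon)$-null, which is a contradiction.
\end{proof}

\begin{theorem}\label{thm:local}
Let $B$ be a separable nuclear $C^*$-algebra.
\begin{enumerate}[(a)]
\item The functor $KK(-,B)$ satisfies excision for every locally split extension of separable $C^*$-algebras. In particular, it is half-exact on separable exact $C^*$-algebras.
\item If $A$ is separable and has the local lifting property, then $KK(A,B)\to E(A,B)$ is an isomorphism.
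\end{enumerate}
\end{theorem}

\begin{proof}
(a) Let $0\to J\to A\xrightarrow{q}Q\to0$ be locally split. An element of $N_q\otimes L$ is a function on $(0,1]$ with values in the mapping cone of $q\otimes\id_L$. If it vanishes in $SCQ\otimes L$, its values lie in $\ker(q\otimes\id_L)=J\otimes L$. Hence \eqref{eq:N} is locally split, and it remains so after suspension and stabilization. Lemmas~\ref{lem:contr} and~\ref{lem:vanish} give $KK_*(N_q,B)=0$.

(b) Put $A_0=SA\otimes\K$, so that $A_0\omax L=A_0\otimes L$. Let $(\varphi_t)$ be an asymptotic morphism from $A_0$ to a nuclear $C^*$-algebra $B_0$. Every sequence $t_i\to\infty$ gives a $*$-homomorphism $A_0\to(B_0)_\infty$, which is automatically spatial. So Lemma~\ref{lem:lift} shows that for every finite $F\subset A_0$,
\[
\lim_{t\to\infty}\ \inf_{\psi\text{ c.p.c.}}\ \max_{a\in F}\|\psi(a)-\varphi_t(a)\|=0.
\]
An approximation at time $t$ remains valid at nearby times. Letting $F$ grow slowly with $t$ through a dense subset, and patching with a partition of unity on $T$, we obtain a c.p.c.\ asymptotic morphism that is asymptotically equal to $(\varphi_t)$.

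By Theorem~\ref{thm:HLT}, the case $B_0=SB\otimes\K$ gives surjectivity. The case $B_0=C([0,1],SB\otimes\K)$ gives injectivity, because asymptotically equal c.p.c.\ asymptotic morphisms are joined by a straight line homotopy.
\end{proof}

Nuclearity of $B$ in part (a) cannot be weakened to exactness. The proof combines the use of the Gromov boundary in \cite{Sk88} with central extensions of Kazhdan groups, which Ioana, Spaas and Wiersma \cite{ISW} used to obstruct lifting properties.

\begin{theorem}\label{thm:exact}
There is a separable exact $C^*$-algebra $N$ which is an extension of one contractible $C^*$-algebra by another, and which satisfies $KK(N,N)\neq0$. Thus $E(N,N)=0$, and neither $KK(-,N)$ nor $KK(N,-)$ is half-exact on separable exact $C^*$-algebras.
\end{theorem}

\begin{proof}
Let $\Lambda$ be a hyperbolic group with property (T) and $H^2(\Lambda,\mathbb{Q})\neq0$. Random groups at a density between $1/3$ and $1/2$ provide examples: they are hyperbolic Kazhdan groups with aspherical presentations that have more relators than generators \cite{Zuk,KoKo,Oll}. Let $\tL$ be a central extension of $\Lambda$ by $\Z=\langle z\rangle$ whose class has infinite order. Then $\tL$ has finite abelianization, and so has property (T) \cite[Theorem 1.7.11]{BHV}. It acts amenably on $\partial\Lambda$, so $A=C^*_r(\tL)$ is exact \cite[Chapter 5]{BO}.

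Let $J\subset A$ be the ideal generated by $z-1$, and let $q\colon A\to Q$ be the quotient map. The algebra $N=N_q$ is exact, being a subalgebra of $C_0((0,1],A\oplus CQ)$. In view of \eqref{eq:N}, we have to show that $J\to C_q$ is not a $KK$-equivalence.

Choose $\zeta_n\neq1$ in the unit circle with $\zeta_n\to1$. Let $\mathcal{H}_n$ be the Hilbert space of functions $\xi$ on $\tL$ such that $\xi(z^{-1}g)=\zeta_n\xi(g)$ and $|\xi|\in\ell^2(\Lambda)$. Let $\lambda_n$ and $\rho_n$ be the left and right translation representations on $\mathcal{H}_n$, so that $\lambda_n(z)=\zeta_n$ and $\rho_n(z)=\bar\zeta_n$. Being induced from an amenable subgroup, $\lambda_n$ extends to $A$. Put $D_n=C^*(\rho_n(\tL))$, and let $\mu_n$ be the product representation of $A\omax D_n$ on $\mathcal{H}_n$.

The multiplication action of $C(\Lambda\cup\partial\Lambda)$ on $\mathcal{H}_n$ is covariant for $\lambda_n$, and commutes with $\rho_n$ modulo compact operators. In the Calkin algebra, the image of $A$ is therefore contained in a quotient of the nuclear algebra $C(\partial\Lambda)\rtimes\tL$ that commutes with the image of $D_n$. Hence
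\begin{equation}\label{eq:AO}
\mu_n\big(\ker(A\omax D_n\to A\otimes D_n)\big)\subset K(\mathcal{H}_n).
\end{equation}

For a $C^*$-algebra $R$, let $U(R)$ be the closure of the image of $R\odot C^*(\tL)$ in $\prod_nR\omax D_n$, and let $I(R)$ be the kernel of $U(R)\to\prod_nR\otimes D_n$. The functors $U$ and $I$ commute with tensoring by $C[0,1]$ and by $\K$, and they preserve inclusions of ideals. They also preserve split extensions: if $s$ splits $p\colon R\to R/R_0$, then $\id-U(sp)$ maps $U(R)$ into $U(R_0)$, as one sees on elementary tensors. Thus $R\mapsto K_0(I(R))$ is homotopy invariant, stable and split exact, and so it factors through $KK$.

The diagonal representation of $\tL$ maps the Kazhdan projection to a projection $\Pi=(\Pi_n)\in U(A)$. By Fell's absorption principle, $\Pi\in I(A)$. In $Q\omax D_n$ the element $z$ is represented by the scalar $\bar\zeta_n\neq1$, so $\Pi_n\in J\omax D_n$. The c.p.c.\ map $\sigma$ in \eqref{eq:sigma} induces a map $U(A)\to U(C_q)$ which fixes each component $\Pi_n$. The image of $\Pi$ is therefore a projection in $I(C_q)$, and it lifts $\Pi$ along $C_q\to A$.

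Suppose that $J\to C_q$ is a $KK$-equivalence. Then $[\Pi]\in K_0(I(A))$ comes from $K_0(I(J))$. Let $J_k$ be the ideal of $A$ generated by the functions of $z$ that vanish within distance $1/k$ of $1$. The union of the $U(J_k)$ is dense in $U(J)$, and hence the union of the $I(J_k)=I(J)\cap U(J_k)$ is dense in $I(J)$. So $[\Pi]$ comes from $K_0(I(J_k))$ for some $k$. For large $n$ we have $\lambda_n(J_k)=0$, and \eqref{eq:AO} then shows that $\mu_n(\Pi_n)$ has class zero in $K_0(K(\mathcal{H}_n))$. Thus $\mu_n(\Pi_n)=0$. But the functions in $\mathcal{H}_n$ supported on $\langle z\rangle$ are fixed by every $\lambda_n(g)\rho_n(g)$, which is a contradiction.
\end{proof}

\section{A group \texorpdfstring{$C^*$}{C*}-algebra}\label{sec:group}

We return to the notation of Section~\ref{sec:kazhdan}. Let $z$ be the generator of the centre of $\Gamma$ with $c=1$, and put
\[
G=\Gamma/\langle z\rangle=(\Z^3\oplus\Z^3)\rtimes SL_3(\Z),
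\]
where $SL_3(\Z)$ acts by the standard representation and its dual. Since $\pi_n(z)=\exp(2\pi i/p_n)$ tends to $1$, the $\pi_n$ define extensions of $C^*(G)$ by $\K$. Extensions of this kind are known to be non-invertible \cite{Was,ISW}, and related examples are not invertible up to homotopy \cite{MT2}. We show that most of them are not equivalent to an invertible extension even in $E$-theory.

\begin{theorem}\label{thm:group}
The comparison map $K^1(C^*(G))\to E_1(C^*(G),\C)$ has uncountable cokernel.
\end{theorem}

\begin{proof}
Put $A=C^*(G)$. By \cite{DL}, the group $E_1(A,\C)$ consists of the homotopy classes of asymptotic morphisms from $SA$ to $\K$. The classes coming from $K^1(A)$ have representatives of the form
\begin{equation}\label{eq:gamma}
\gamma_t(f\otimes a)=f(u_t)s(a),
\end{equation}
where $s\colon A\to L$ is c.p.c.\ and $(u_t)$ is an approximate unit of $\K$; see \cite{CH} or \cite[Section 5]{DWW}.

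For an arbitrary subset $\omega\subset\N$, with indicator function $1_\omega$, define $*$-homomorphisms $\varphi^\omega_t\colon SC^*(\Gamma)\to K(\bigoplus_nH_n)=\K$ by
\[
\varphi_t^\omega(f\otimes a)=1_\omega(n)\,f(t-n+1)\,\pi_n(a)\qquad\text{for }t\in[n-1,n].
\]
As $\pi_n(z)\to1$, the resulting $*$-homomorphism to $\As\K$ factors through $SA$. We shall show that the map sending $\omega$ to the class of $\varphi^\omega$ in the cokernel has countable fibres.

Let $P_A\in A\omax D$ be the image of the Kazhdan projection under the diagonal representation of $\Gamma$. Then $(\id\otimes\ev_n)(P_A)=0$ for every $n$, because $z$ acts there by a scalar different from $1$. It follows that $P_A$ vanishes in $A\otimes D$.

An asymptotic morphism $\Phi$ from $SA$ to a $C^*$-algebra $B$ induces a $*$-homomorphism $\Phi_D\colon S(A\omax D)\to\As(B\otimes D)$. Put $b(r)=\exp(2\pi ir)-1$, and represent the unitary $1+\Phi_D(b\otimes P_A)$ by a continuous family $w_t\in1+B\otimes D$. Then $w_t$ is invertible for large $t$, and
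\begin{equation}\label{eq:w}
\lim_{t\to\infty}(\id\otimes\ev_n)(w_t)=1\qquad\text{for each }n.
\end{equation}
For $\gamma$ as in \eqref{eq:gamma}, we have $\|\gamma_D(b\otimes x)\|\leq\|b\|\,\|x\|_{\min}$, so we may take $w_t=1$. For $\varphi^\omega$, we lift $P_A$ to the Kazhdan projection in $C^*(\Gamma)\omax D$, which $\pi_n\otimes\id$ maps to $P_n$. So we may take
\begin{equation}\label{eq:wo}
w_t=1+1_\omega(n)\,b(t-n+1)\,P_n\qquad\text{for }t\in[n-1,n].
\end{equation}

Suppose that $\varphi^\omega$ and $\varphi^{\omega'}$ have the same class in the cokernel. Then there is a homotopy $\Phi$ from $\varphi^\omega$ to $\varphi^{\omega'}\oplus\gamma$, for some $\gamma$ as in \eqref{eq:gamma}. It gives a continuous family $w_t(r)\in1+\K\otimes D$, for $t\in T$ and $r\in[0,1]$. After a perturbation that tends to zero with $t$, we may assume that at $r=0$ and $r=1$ this family is given by the formulas above. In particular $w_m(0)=w_m(1)=1$ for all integers $m$.

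Fix an integer $m$ such that $w_t(r)$ is invertible for all $t\geq m$ and all $r$. The loop $r\mapsto w_m(r)$ defines a class $x\in K_1(S(\K\otimes D))\cong K_0(D)$. Let $n>m$. By \eqref{eq:w}, there is an integer $m'>n$ such that $(\id\otimes\ev_n)(w_{m'}(r))$ is within $1/2$ of $1$ for all $r$. The family $(\id\otimes\ev_n)(w_t(r))$ is invertible on the rectangle $[m,m']\times[0,1]$, so its winding number around the boundary is zero. The side $t=m'$ contributes nothing, and the side $t=m$ has winding number $(\ev_n)_*(x)$. By \eqref{eq:wo}, the other two sides have winding numbers $1_\omega(n)$ and $1_{\omega'}(n)$. Therefore
\[
1_\omega(n)-1_{\omega'}(n)=(\ev_n)_*(x)\qquad\text{for all }n>m.
\]
The group $K_0(D)$ is countable. For a given $\omega'$, there are thus only countably many possibilities for $\omega$.
\end{proof}

\end{document}
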